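\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\ep{\varepsilon}
\def\f{\varphi}
\def\E{\mathcal E}
\def\A{\mathcal A}
\def\Dm{\mathcal D^m}
\def\proof{\noindent{\textbf{Proof. }}}
\def\QED{\hfill $\square$\goodbreak\medskip}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\begin{document}

\title{Infinitely many solutions in non-critical dimensions\\
for Brezis--Nirenberg problems of arbitrary real order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the critical equation for the Dirichlet Laplacian of real order $m>0$, perturbed by
$\lambda(-\Delta)^s$, in a smooth bounded domain. If $n\ge 4m-2s$ and $m-s$ is not
too small ($m-s\ge\frac12$ is always enough), it has infinitely many solutions for almost every
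$\lambda>0$. The domain need not be symmetric or convex, and the dimensions below the
compactness range $n>6m-4s$ are included.
\end{abstract}

\section{Introduction}

Fix real numbers $0\le s<m<\frac n2$ and a bounded domain $\Omega\subset\R^n$ of class $C^\infty$.
We are concerned with the Dirichlet problem for the equation
\begin{equation}\label{eq:problem}
(-\Delta)^mu=\lambda(-\Delta)^su+|u|^{2^*_m-2}u\quad\text{in }\Omega,\qquad 2^*_m=\frac{2n}{n-2m}.
\end{equation}
The operators are defined by the Fourier transform and act on functions that vanish outside
$\overline\Omega$; see Section \ref{S:prel}.

For $m=1$, $s=0$, Brezis and Nirenberg \cite{BN} found a ground state for all small $\lambda>0$
when $n\ge4$. Musina and Nazarov \cite{MN} obtained the same conclusion for arbitrary real orders
under the condition
\begin{equation}\label{eq:noncritical}
s\ge 2m-\frac n2 .
\end{equation}
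In their terminology, such a dimension $n$ is not critical.

Equation (\ref{eq:problem}) is odd in $u$, and with a subcritical exponent it would have infinitely
many solutions. This leads to the following question: \emph{does condition (\ref{eq:noncritical}),
which restores the ground state, also restore infinitely many solutions in an arbitrary domain?}

The known approach to multiplicity needs a larger dimension. Devillanova and Solimini
\cite{DS} obtained infinitely many solutions for $m=1$, $s=0$, $n\ge7$, by proving that bounded
sequences of solutions to subcritical approximations are compact. For integer orders, the
corresponding a priori bounds of Carletti and Premoselli \cite{CP} require $n>6m-4s$. Such a
restriction cannot be removed from the method. Indeed, for $m=1$, $s=0$, $n=4,5,6$ and small
$\lambda$ there are no radial nodal solutions in a ball \cite{ABP}, so the radial nodal solutions
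of the subcritical problems blow up.

Our main result does not rely on this compactness. Theorem \ref{T:main} is a sharper version of it.

\bigskip
\noindent{\bf THEOREM.}
{\em Assume (\ref{eq:noncritical}) and
\begin{equation}\label{eq:gap}
m-s>\frac12\cdot\frac{n-2m}{n-2m+1}.
\end{equation}
Then for almost every $\lambda>0$ the Dirichlet problem for (\ref{eq:problem}) has a sequence of
solutions whose energies tend to infinity.}

\medskip

Condition (\ref{eq:gap}) is automatic in the following cases.

\begin{itemize}
\item It holds if $m-s\ge\frac12$, hence for all integer orders. For $s=0$ and any real
$m\ge\frac12$ the theorem thus covers every $n\ge4m$. For the Laplacian this includes the
borderline dimension $n=6$.
\item If $n>2m+1$, it holds in the whole intermediate range $4m-2s\le n\le 6m-4s$.
\item If $s=0$ and $n\ge2$, it holds in the whole range $4m\le n\le 6m$.
\end{itemize}

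We do not know whether the exceptional set of parameters is empty. Outside the
eigenvalues there is always at least one pair of nontrivial solutions, see Theorem \ref{T:one}.

Among the earlier multiplicity results, Clapp and Weth \cite{CW} treat $m=1$, $n\ge4$ in a general
domain and find a finite number of solutions, depending on $n$. Infinitely many solutions
were found by Fortunato and Jannelli \cite{FJ} in rotationally symmetric domains for $n\ge4$, and by
Sun, Wei and Yang \cite{SWY} in the three-dimensional ball. The result of \cite{DS} was carried over
to the spectral fractional Laplacian, with $m<1$ and $n>6m$, in \cite{YYY}. For existence
results with $m\ne1$ we also refer to \cite{Gaz}, \cite{SV}.

The idea of the proof is to construct minimax levels that hardly depend on $\lambda$. Place $N$
bubbles of equal size and alternating signs on a line. Neighbours repel each other, and the chain
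has to fit into $\Omega$, so the bubbles are very small. By (\ref{eq:gap}), the total effect of the
lower order term on the chain tends to zero as $N\to\infty$. When $N$ is a power of $2$, the set
of these chains links with an explicit cycle. The resulting level is almost constant in $\lambda$,
and so for most $\lambda$ it carries approximate solutions with small $H^s$ norm. They may blow up,
but by (\ref{eq:noncritical}) their weak limit is not zero. In this way we find nontrivial solutions
with arbitrarily small $H^s$ norm.

Several ingredients come from elsewhere. Differentiating a minimax level in a parameter is Struwe's
monotonicity trick \cite{St}, see also \cite{Je}. The use of the topology of multi-bubble
configurations goes back to Bahri and Coron \cite{BC}. Aligned bubbles with alternating signs appear,
for symmetric domains, in \cite{BDP}. Our cycle is the one behind the iterated homology
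operations on configuration spaces \cite{CLM}. Excluding blow-up by a local Pohozaev inequality is the
strategy of \cite{DS}.

\medskip

Section \ref{S:prel} collects notation and two known results. In Section \ref{S:estimates} we
estimate the energy near a chain, uniformly in its length. Section \ref{S:limit} deals with weak
limits, and Section \ref{S:minimax} contains the minimax argument.

\section{Preliminaries}\label{S:prel}

We write
$$
\alpha=n-2m,\qquad q=2^*_m,\qquad p=q-1,\qquad q'=q/p .
$$
For $0\le r<\frac n2$ let $\mathcal D^r\subset L^{\frac{2n}{n-2r}}(\R^n)$ be the completion of
$C_0^\infty(\R^n)$ for the scalar product
$$
(u,v)_r=\int_{\R^n}(-\Delta)^{\frac r2}u\,(-\Delta)^{\frac r2}v\,dx,
$$
and let $\|\cdot\|_r$ be its norm. On functions supported in a fixed ball this norm is equivalent to
the norm $\|\cdot\|_{H^r}$ of $H^r(\R^n)$. We put
$$
\widetilde H^r(\Omega)=\{u\in\mathcal D^r:\ {\rm supp}\,u\subset\overline\Omega\},\qquad H=\widetilde H^m(\Omega).
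$$
The embedding $H\subset\widetilde H^s(\Omega)$ is compact. Hence $H$ has an orthonormal basis
$(\f_j)$ such that $(\f_j,v)_m=\Lambda_j(\f_j,v)_s$ for all $v\in H$, with eigenvalues
$0<\Lambda_1\le\Lambda_2\le\dots\to\infty$. We set $\Lambda_0=0$.

By a solution of the Dirichlet problem for (\ref{eq:problem}) we mean a critical point in $H$ of
$$
I_\lambda(u)=\frac12\|u\|_m^2-\frac\lambda2\|u\|_s^2-\frac1q\int_{\R^n}|u|^q\,dx .
$$
The functional $I_0$ is defined on all of $\Dm$.

For $1\le T<\infty$ put
$$
f_T(t)=t\min\{|t|^{p-1},\,T|t|^{\frac{p-1}2}\},\qquad f_\infty(t)=|t|^{p-1}t .
$$
For $1\le T\le\infty$ let $F_T(t)=\int_0^tf_T$. Then
\begin{equation}\label{eq:fT}
|f_T(t)|\le|t|^p,\qquad |f_T'(t)|\le p|t|^{p-1},\qquad
\tfrac{q+2}2\,F_T(t)\le tf_T(t)\le qF_T(t).
\end{equation}
Let $I_{\lambda,T}$ be obtained from $I_\lambda$ on replacing $|u|^q/q$ by $F_T(u)$. As $T\to\infty$,
$I_{\lambda,T}$ decreases to $I_\lambda$, uniformly on compact subsets of $H$. Moreover,
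\begin{equation}\label{eq:AR}
I_{\lambda,T}(u)-\tfrac2{q+2}\,I'_{\lambda,T}(u)u\ge
\big(\tfrac12-\tfrac2{q+2}\big)\big(\|u\|_m^2-\lambda\|u\|_s^2\big).
\end{equation}
For finite $T$ the nonlinearity is subcritical, so bounded Palais--Smale sequences are relatively
compact. If $u_T$ is critical for $I_{\lambda,T}$ and $u_T\rightharpoonup u$ in $H$ along a
sequence $T\to\infty$, then $u$ is critical for $I_\lambda$. Indeed, $f_T(u_T)$ is bounded in
$L^{q'}$ and, along a subsequence, converges to $f_\infty(u)$ almost everywhere.

Let $U(x)=c_0(1+|x|^2)^{-\alpha/2}$, with $c_0>0$ chosen so that $(-\Delta)^mU=U^p$, and set
$$
U_{y,\mu}(x)=\mu^{-\frac\alpha2}\,U\Big(\frac{x-y}\mu\Big),\qquad \beta=I_0(U).
$$
We call $U_{y,\mu}$ a bubble. The $n+2$ functions
$$
Z^0=U_{y,\mu},\qquad Z^l=\mu\,\partial_{y_l}U_{y,\mu}\quad(1\le l\le n),\qquad
Z^{n+1}=\mu\,\partial_\mu U_{y,\mu}
$$
are orthogonal in $\Dm$, and their norms do not depend on $y,\mu$. They satisfy
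$|Z^l|\le CU_{y,\mu}$ and $|(-\Delta)^mZ^l|\le CU_{y,\mu}^p$.

The next two facts are known for all real $m\in(0,\frac n2)$.

\begin{Proposition}\label{P:known}
\begin{description}
\item[$i)$] There is $\gamma_0<1$ such that $p\int U_{y,\mu}^{p-1}w^2\,dx\le\gamma_0\|w\|_m^2$ for every
$w\in\Dm$ orthogonal to $Z^0,\dots,Z^{n+1}$.
\item[$ii)$] Let $g\in C_0^\infty(\Omega)$, and let $w\in H$ be the weak solution of $(-\Delta)^mw=g$ in
$\Omega$. Then $w$ is continuous on $\overline\Omega$ and vanishes on $\partial\Omega$.
\end{description}
\end{Proposition}

Statement $i)$ follows from the spectrum of $U^{1-p}(-\Delta)^m$, which is computed by
stereographic projection; see \cite{CFW}. For $ii)$ see \cite[Section 4]{Gr}, where $w$ is shown to be
a smooth multiple of ${\rm dist}(\cdot,\partial\Omega)^m$ near the boundary.

\section{Main estimates}\label{S:estimates}

In this section we assume (\ref{eq:noncritical}) and (\ref{eq:gap}). Positive constants $c,C$ are
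independent of the integer $N\ge2$.

Fix a unit vector $e\in\R^n$. A \emph{chain} is a point
$$
\zeta=(x_1,\mu,d_1,\dots,d_{N-1})\in\mathcal Z_N:=\R^n\times(0,\infty)^N .
$$
We associate with it the centres $x_{i+1}=x_i+\mu d_ie$, the bubbles $U_i=U_{x_i,\mu}$, and
$$
\sigma=\sigma_\zeta=\sum_{i=1}^N(-1)^iU_i,\qquad M=\max_iU_i,\qquad
\E=\E(\zeta)=\sum_{i=1}^{N-1}d_i^{-\alpha}.
$$
Let $Z_i^l$ be the functions $Z^l$ attached to $U_i$, and let $\Pi_i$ be the orthogonal projection of
$\Dm$ onto their span. We agree that $d_0=d_N=\infty$.

We begin with two elementary remarks. First, put $d_{ij}=|x_i-x_j|/\mu$. Jensen's inequality gives
\begin{equation}\label{eq:jensen}
d_{ij}^{-\alpha}\le\E\,|i-j|^{-1-\alpha}\qquad(i\ne j).
\end{equation}
In particular,
\begin{equation}\label{eq:gram}
|(Z_i^l,Z_j^{l'})_m|\le C\int U_i^pU_j\,dx\le Cd_{ij}^{-\alpha}\le C\E\,|i-j|^{-1-\alpha}\qquad(i\neq j).
\end{equation}
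Second, let $G_i$ be the set of points whose nearest centre is $x_i$. Let $g\ge0$ be radial and
nonincreasing, and put $g_j=g(\cdot-x_j)$, $g_0=g_{N+1}=0$. On $G_i$ the values $g_j$ decrease as $j$
moves away from $i$. The rule for alternating sums gives
\begin{equation}\label{eq:leibniz}
0\le g_i-(-1)^i\sum_j(-1)^jg_j\le g_{i-1}+g_{i+1},\qquad
\Big|\sum_j(-1)^jg_j\Big|\le g_i\qquad\text{on }G_i .
\end{equation}

By (\ref{eq:gap}) we can fix $r\in(s,m)$ such that
\begin{equation}\label{eq:r}
2(m-r)\big(1+\tfrac1\alpha\big)>1 .
\end{equation}
By (\ref{eq:noncritical}) we have $4m-2r<n$.

\begin{Lemma}\label{L:estimates}
There are $\eta_0>0$ and $\gamma<1$, independent of $N$, such that for every chain with
$\E\le\eta_0$ and every $w\in\Dm$,
\begin{subequations}
\begin{align}
&I_0(\sigma)\ge N\beta+c\,\E,\label{eq:a}\\
&|I_0'(\sigma)w|\le C\E^{1/q'}\|w\|_m,\label{eq:b}\\
&\textstyle\sum_i\|\Pi_iw\|_m^2\le2\|w\|_m^2,\label{eq:c}\\
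&\textstyle p\int M^{p-1}w^2dx\le\gamma\|w\|_m^2+C\sum_i\|\Pi_iw\|_m^2,\label{eq:d}\\
&\|\sigma\|_r^2\le CN\mu^{2(m-r)}.\label{eq:e}
\end{align}
\end{subequations}
\end{Lemma}

By scaling we may take $\mu=1$ in the proof. All the gaps $d_i$ are large when $\eta_0$ is small.

\medskip
\noindent{\bf Proof of (\ref{eq:a}) and (\ref{eq:b}).}
Define $M_1=\max\{U_{i-1},U_{i+1}\}$ on $G_i$, and fix $\kappa$ with $1<\kappa<\min\{q',q/2\}$.
Then $U^{q-\kappa}$ is integrable. On $G_i$ we have $M=U_i$ and
$M_1\le\min\{M,\,C(d_{i-1}^{-\alpha}+d_i^{-\alpha})\}$. Therefore
\begin{equation}\label{eq:errors}
\int M^{q-t}M_1^t\,dx\le C\sum_id_i^{-\alpha\kappa}\le C\E^\kappa\qquad\text{for }\kappa\le t\le q .
\end{equation}
This applies to $t=2$, $t=p$ and $t=q'$. Also
$\int_{\R^n\setminus G_i}U_i^q\,dx\le C(d_{i-1}^{-n}+d_i^{-n})$ and $n>\alpha\kappa$, so that
$$
\int M^q\,dx=N\int U^q\,dx+O(\E^\kappa).
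$$

Let $\rho=(-\Delta)^m\sigma=\sum_j(-1)^jU_j^p$. By (\ref{eq:leibniz}), on $G_i$ we can write
$$
(-1)^i\sigma=M-R,\quad 0\le R\le2M_1,\qquad (-1)^i\rho=M^p+O(M_1^p).
$$
It follows that
$$
\rho\sigma=M^q-M^pR+O(MM_1^p),\qquad |\sigma|^q=M^q-qM^pR+O(M^{q-2}M_1^2).
$$
Since $\|\sigma\|_m^2=\int\rho\sigma\,dx$, we arrive at
$$
I_0(\sigma)=N\beta+\frac12\int M^pR\,dx+O(\E^\kappa).
$$
On the unit ball centred at $x_i$, $i<N$, the rule for alternating sums also gives
$$
R\ge U_{i+1}-U_{i+2}\ge c_0\big((1-o(1))\,d_i^{-\alpha}-(1+o(1))\,(d_i+d_{i+1})^{-\alpha}\big),
$$
where $o(1)\to0$ as $\eta_0\to0$. By convexity,
$(d_i+d_{i+1})^{-\alpha}\le2^{-\alpha-1}(d_i^{-\alpha}+d_{i+1}^{-\alpha})$. We sum over $i$ and use
$R\ge0$ outside these balls, to get
$$
\int M^pR\,dx\ge c\,(1-2^{-\alpha}-o(1))\,\E .
$$
This proves (\ref{eq:a}).

Next, $|\rho-|\sigma|^{p-1}\sigma|\le CM^{p-1}M_1$. By (\ref{eq:errors}) with $t=q'$, the $L^{q'}$
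norm of this function is at most $C\E^{1/q'}$. The Sobolev inequality gives (\ref{eq:b}).

\medskip
\noindent{\bf Proof of (\ref{eq:c}) and (\ref{eq:d}).}
Let $S_1,\dots,S_N$ be bounded operators from $\Dm$ into Hilbert spaces. Schur's test, applied to the
matrix $(S_iS_j^*)$, gives
\begin{equation}\label{eq:schur}
\sum_i\|S_iw\|^2\le\Big(\max_i\sum_j\|S_iS_j^*\|\Big)\|w\|_m^2 .
\end{equation}
Taking $S_i=\Pi_i$ and using (\ref{eq:gram}) we obtain (\ref{eq:c}).

Put $\ell_i=\min\{d_{i-1},d_i\}$, and let $B_i\subset G_i$ be the ball with centre $x_i$ and radius
$\ell_i^{\alpha/n}\le\ell_i/4$. The integral of $M^q$ over the complement of $\bigcup B_i$ is at most
$C\sum\ell_i^{-\alpha}\le C\E$. By the H\"older and Sobolev inequalities, this complement
contributes at most $C\E^{2m/n}\|w\|_m^2$ to the left side of (\ref{eq:d}). The remaining part is
$\sum_i\|A_iw\|_{L^2}^2$, where
$$
A_i:\Dm\to L^2(B_i),\qquad A_iw=(pU_i^{p-1})^{1/2}w,\qquad \|A_i\|\le C.
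$$

By (\ref{eq:gap}) we have $2m(1+\alpha)>\alpha$, whence $4m(1+\alpha)>\alpha+2m=n$. So we can choose
$\vartheta$ with
$$
\frac1{1+\alpha}<\vartheta<\min\Big\{1,\frac{4m}n\Big\}.
$$
Then $U^{p-1}\le C|x|^{-n\vartheta}$, and
$$
b_i^2:=\int_{B_i}U_i^{p-1}dx\le C\ell_i^{\alpha(1-\vartheta)}\le Cd_{ij}^{\alpha(1-\vartheta)}
\qquad\text{for all }j\ne i.
$$
The kernel of $(-\Delta)^{-m}$ is a multiple of $|x-y|^{-\alpha}$, and
${\rm dist}(B_i,B_j)\ge d_{ij}/2$. Thus for $i\ne j$,
$$
\|A_iA_j^*\|\le Cb_ib_jd_{ij}^{-\alpha},\qquad \|A_i\Pi_j\|\le Cb_id_{ij}^{-\alpha},\qquad
\|\Pi_i\Pi_j\|\le Cd_{ij}^{-\alpha}.
$$
Now take $S_i=A_i(1-\Pi_i)$. Expanding the product and using (\ref{eq:jensen}), we find
$$
\|S_iS_j^*\|\le Cd_{ij}^{-\alpha\vartheta}\le C\E^\vartheta|i-j|^{-(1+\alpha)\vartheta}\qquad(i\ne j).
$$
Moreover $\|S_i\|^2\le\gamma_0$ by Proposition \ref{P:known}. Hence (\ref{eq:schur}) yields
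$\sum\|S_iw\|^2\le(\gamma_0+C\E^\vartheta)\|w\|_m^2$. Since $A_i=S_i+A_i\Pi_i$, Young's inequality
gives (\ref{eq:d}) with $\gamma=(1+\gamma_0)/2$, if $\eta_0$ is small.

\medskip
\noindent{\bf Proof of (\ref{eq:e}).}
The function $g=(-\Delta)^{r/2}U$ is the Riesz potential of order $2m-r$ of $U^p$. It is therefore
positive, radial and decreasing. It decays like $|x|^{2m-r-n}$, so it lies in $L^2(\R^n)$. By
(\ref{eq:leibniz}), $|(-\Delta)^{r/2}\sigma|^2\le\sum_ig_i^2$, and it remains to integrate.
\QED

From now on we fix $k\ge0$ and a compact interval $J\subset(\Lambda_k,\Lambda_{k+1})$. Let $Y$ be the
span of $\f_1,\dots,\f_k$, and let $\Pi_Y$ be the orthogonal projection onto $Y$. For $u\in\Dm$ and
$\zeta\in\mathcal Z_N$ we put
$$
D(u,\zeta)=\E(\zeta)+\|u-\sigma_\zeta\|_m^2 .
$$

\begin{Proposition}\label{P:lower}
There are $\eta,c_*>0$, independent of $N$, and positive numbers $\ep_N\to0$ with the following
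properties. Let $u\in\Dm$ and $\zeta\in\mathcal Z_N$ satisfy $D(u,\zeta)\le\eta$ and
$\Pi_i(u-\sigma_\zeta)=0$ for all $i$. Then
\begin{description}
\item[$i)$] $I_0(u)\ge N\beta+c_*D(u,\zeta)$;
\item[$ii)$] if moreover $u\in H$ and $\Pi_Yu=0$, then
$I_\lambda(u)\ge N\beta+c_*D(u,\zeta)-\ep_N$ for all $\lambda\in J$.
\end{description}
\end{Proposition}

\proof
Put $w=u-\sigma$, $D=D(u,\zeta)$ and $\gamma_*=\max\{\gamma,(\max J)/\Lambda_{k+1}\}<1$. For every
$\tau>0$ and all real $a,b$,
$$
\tfrac1q|a+b|^q\le\tfrac1q|a|^q+|a|^{p-1}ab+\tfrac{p+\tau}2|a|^{p-1}b^2+C_\tau|b|^q .
$$
We take $\tau=(1-\gamma_*)/2$ and use Lemma \ref{L:estimates} together with $|\sigma|\le M$. This gives
\begin{multline*}
I_0(u)\ge N\beta+c\,\E+\tfrac{1-\gamma_*}4\|w\|_m^2-C\E^{1/q'}\|w\|_m-C\|w\|_m^q\\
+\tfrac12\Big(\gamma_*\|w\|_m^2-p\int M^{p-1}w^2dx\Big).
\end{multline*}
Since $q'<2<q$, for small $\eta$ we obtain
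\begin{equation}\label{eq:expansion}
I_0(u)\ge N\beta+c_*D+\tfrac12\Big(\gamma_*\|w\|_m^2-p\int M^{p-1}w^2dx\Big).
\end{equation}
Now $i)$ follows from (\ref{eq:d}).

Assume $u\in H$. Then $w=-\sigma$ outside $\overline\Omega$. On the ball $B(x_i,\mu)$ we have
$|\sigma|\ge c\mu^{-\alpha/2}$ by (\ref{eq:leibniz}), so
$$
\mu^{-n}\,|B(x_i,\mu)\setminus\Omega|\le C\int|w|^qdx\le C\eta^{q/2}.
$$
For small $\eta$, at least half of each of these balls lies in $\Omega$. Thus $\mu\le C$ and
$|x_i|\le C$. In particular $\mu d_{1N}\le C$, and (\ref{eq:jensen}) gives
$\mu\le CN^{-1-1/\alpha}$. By (\ref{eq:r}),
\begin{equation}\label{eq:small}
N\mu^{2(m-r)}\to0\quad\text{as }N\to\infty,\ \text{uniformly in }u,\zeta .
\end{equation}
Together with (\ref{eq:e}), this also shows that $\|u\|_s\le C$.

In view of (\ref{eq:expansion}), it is enough to prove the following. For any sequence
$(u_N,\zeta_N)$ as in $ii)$ with $N\to\infty$, we have along a subsequence
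\begin{equation}\label{eq:claim}
p\int M^{p-1}w_N^2\,dx+(\max J)\,\|u_N\|_s^2\le\gamma_*\|w_N\|_m^2+o(1).
\end{equation}
We may assume that $w_N\rightharpoonup v$ in $\Dm$. By (\ref{eq:e}) and (\ref{eq:small}),
$\sigma_{\zeta_N}\to0$ in $\mathcal D^r$. Hence $u_N\to v$ strongly in $H^s_{\rm loc}(\R^n)$, and $v\in H$. The
conditions $(u_N,\f_j)_s=0$, $j\le k$, pass to the limit. Therefore
\begin{equation}\label{eq:low}
(\max J)\,\|u_N\|_s^2\le\gamma_*\|v\|_m^2+o(1).
\end{equation}

Next we claim that
\begin{equation}\label{eq:decouple}
\int M^{p-1}v^2dx+\sum_i\|\Pi_iv\|_m^2\to0 .
\end{equation}
These quadratic forms are uniformly bounded on $\Dm$ by (\ref{eq:c}) and (\ref{eq:d}). So it suffices to
check (\ref{eq:decouple}) for $v\in C_0^\infty(\R^n)$. We have
$\|\Pi_iv\|_m^2\le C(\int U_i^p|v|\,dx)^2\le C\int U_i^{p-1}v^2dx$ and
$$
U_i^{p-1}\le C\mu^{2(m-r)}|x-x_i|^{-(4m-2r)} .
$$
As $4m-2r<n$, the left side of (\ref{eq:decouple}) is at most $C_vN\mu^{2(m-r)}$, which tends to zero.

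Finally, apply (\ref{eq:d}) to $w_N-v$. By (\ref{eq:decouple}) and $\Pi_iw_N=0$,
$$
p\int M^{p-1}w_N^2\,dx\le\gamma\|w_N-v\|_m^2+o(1).
$$
Adding (\ref{eq:low}) we get (\ref{eq:claim}), because
$\|w_N\|_m^2=\|w_N-v\|_m^2+\|v\|_m^2+o(1)$.
\QED

\section{Nontrivial weak limits}\label{S:limit}

The next result replaces compactness. It does not need (\ref{eq:gap}).

\begin{Proposition}\label{P:limit}
Assume (\ref{eq:noncritical}), and let $\lambda>0$ be different from all $\Lambda_j$. Let
$T_h\in[1,\infty]$, and let $u_h\ne0$ be a critical point of $I_{\lambda,T_h}$. If $(u_h)$ is bounded
in $H$, then $\inf_h\|u_h\|_s>0$.
\end{Proposition}

\proof
All functions below are supported in a fixed ball. Between such functions, $(-\Delta)^t$, $t\geq0$,
acts as a pseudodifferential operator of order $2t$. We use two standard rules for these operators.
The order of a commutator is at most the sum of the orders minus one. The operator $\psi_1B\psi_2$ has a smooth
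kernel if the cutoff functions $\psi_1,\psi_2$ have disjoint supports.

Suppose that $\|u_h\|_s\to0$. Then $u_h\rightharpoonup0$ in $H$. The functions
$v_h=u_h/\|u_h\|_s$ are weak solutions of
\begin{equation}\label{eq:vh}
\mathcal Lv_h=V_hv_h\ \text{ in }\Omega,\qquad \mathcal L=(-\Delta)^m-\lambda(-\Delta)^s,\qquad
0\le V_h\le|u_h|^{p-1}.
\end{equation}
Passing to a subsequence, we assume that $v_h\rightharpoonup v$ in $\widetilde H^s(\Omega)$ and that
the measures $|u_h|^qdx$ converge weakly. The limit measure has finitely many atoms above any
given positive mass. By the H\"older and Sobolev inequalities, there is thus a finite set
$\Sigma\subset\overline\Omega$ such that every point outside $\Sigma$ is the centre of a ball $B$ with
\begin{equation}\label{eq:smallV}
\int_BV_hw^2dx\le\tfrac12\|w\|_m^2\qquad\text{for all }w\in\Dm\text{ and all large }h.
\end{equation}

\noindent{\bf Step 1.} {\em Fix an integer $K>m$. For every $\psi\in C_0^\infty(\R^n\setminus\Sigma)$ and
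all large $h$,}
\begin{equation}\label{eq:cacc}
\|\psi v_h\|_{H^m}\le C_\psi\|v_h\|_{H^{m-K}} .
\end{equation}
By a partition of unity it is enough to treat $\psi=\xi^K$, where $\xi\in C_0^\infty(B)$ and $B$ is as in
(\ref{eq:smallV}). Put $y_j=\|\xi^{K-j}v_h\|_{H^{m-j}}$ for $0\le j\le K$. Taking commutators
repeatedly, we write
$$
\xi^K\mathcal L=\mathcal L\,\xi^K+\sum_{j=1}^KR_j\,\xi^{K-j},
$$
with $R_j$ of order at most $2m-j$. Testing (\ref{eq:vh}) with $\xi^{2K}v_h$ gives
$$
\tfrac12\|\xi^Kv_h\|_m^2\le\lambda\|\xi^Kv_h\|_s^2+Cy_0(y_1+\dots+y_K).
$$
We interpolate $H^s$ between $H^m$ and $H^{m-K}$, and deduce that $y_0\le C(y_1+\dots+y_K)$.

For $0<j<K$, move one factor $\xi$ across $(1-\Delta)^{m-j}$ in the quadratic form that defines
$y_j^2$. This gives $y_j^2\le y_{j-1}y_{j+1}+Cy_jy_{j+1}$, and so
$y_j\le\tau y_{j-1}+C_\tau y_{j+1}$ for every $\tau>0$. By induction on $j$ we get
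$y_j\le\tau y_0+C_\tau y_{j+1}$, and then $y_j\le\tau y_0+C_\tau y_K$, again for every $\tau>0$. Hence
$y_0\le Cy_K$, as claimed.

\medskip
\noindent{\bf Step 2.} {\em We have $v=0$.}

Condition (\ref{eq:noncritical}) is equivalent to $(p-1)\frac{2n}{n+2s}\le q$. So $V_h$ is bounded in
$L^{\frac{2n}{n+2s}}$. Since $v_h$ is bounded in $L^{\frac{2n}{n-2s}}$, the products $V_hv_h$ are bounded in
$L^1$. We may assume that they converge weakly to a measure $\varrho$ on $\overline\Omega$.

As $(p-1)q'<q$, we have $V_h\to0$ in $L^{q'}$. By Step 1, $v_h$ is locally bounded in $L^q$ outside
$\Sigma$. Thus $\varrho$ is supported in $\Sigma$. Inside $\Omega$ we have
$\varrho=\mathcal Lv\in H^{s-2m}_{\rm loc}$. But $2m-s\le\frac n2$, again by (\ref{eq:noncritical}), so
this space contains no Dirac mass. Therefore $\varrho$ is supported in $\partial\Omega$.

Define $z\in H$ by $(z,\cdot)_m=\lambda(v,\cdot)_s$ on $H$. Take $g,w$ as in Proposition
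\ref{P:known} $ii)$, test (\ref{eq:vh}) with $w$ and let $h\to\infty$. Since $\int w\,d\varrho=0$, we obtain
$$
\int gv\,dx=\lambda(v,w)_s=(z,w)_m=\int gz\,dx .
$$
Hence $v=z\in H$. As $\lambda$ is not an eigenvalue, $v=0$.

\medskip
It follows that $\|v_h\|_{H^{m-K}}\to0$. Write $\Sigma=\{a_j\}$, and let $\chi_j$ be cutoff functions
with disjoint supports, equal to $1$ near $a_j$. For every pseudodifferential operator $\mathcal B$ of
order at most $2m$ we then have
\begin{equation}\label{eq:local}
\langle\mathcal Bv_h,v_h\rangle=\sum_j\langle\mathcal B(\chi_jv_h),\chi_jv_h\rangle+o(1).
\end{equation}
To see this, put $\psi=1-\sum\chi_j$. Split each $\chi_j$ into a part supported away from
${\rm supp}\,\psi$ and a part that vanishes near $\Sigma$. Every term omitted in (\ref{eq:local}) is then
a sum of terms $\langle\mathcal B(\psi_1v_h),\psi_2v_h\rangle$ in which $\psi_1,\psi_2$ either have disjoint
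supports or both vanish near $\Sigma$. Such terms tend to zero, by smoothness of the kernel in
the first case and by (\ref{eq:cacc}) in the second.

\medskip
\noindent{\bf Step 3.} {\em A Pohozaev inequality.}

Let $\nu_j$ be the inner unit normal at $a_j$ if $a_j\in\partial\Omega$, and $\nu_j=0$ otherwise. Put
$$
X(x)=\sum_j\omega_j(x)\,(x-a_j+\nu_j),
$$
where the $\omega_j\ge0$ are cutoff functions with small disjoint supports, equal to $1$ near $a_j$.
The inner normal component of $X$ is nonnegative on $\partial\Omega$. So the flow $\Phi_t$ of $X$ maps
$\overline\Omega$ into itself for $t\ge0$. Define $u^t$ by
$$
u^t\circ\Phi_t=(\det D\Phi_t)^{-1/q}\,u .
$$
This is a strongly continuous group on each Sobolev space $H^\ell(\R^n)$. Its generator is
$-\mathcal X$, where $\mathcal X=X\cdot\nabla+\frac1q\,{\rm div}X$, and it preserves $H$ for $t\ge0$.

Fix $h$, and write $u=u_h$, $T=T_h$. Since $u$ is critical, (\ref{eq:fT}) gives for $w\in H$
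$$
I_{\lambda,T}(u+w)-I_{\lambda,T}(u)\ge\tfrac12\|w\|_m^2-\tfrac\lambda2\|w\|_s^2
-C\int\big(|u|^{p-1}w^2+|w|^q\big)dx .
$$
Split $|u|^{p-1}$ into a bounded part and a part that is small in $L^{n/2m}$, and interpolate. We see
that the right side is at least $-C_u\|w\|^2_{H^{-1}}$ when $\|w\|_m$ is small. For $w=u^t-u$ and
$t\downarrow0$ we have $\|w\|_m\to0$ and $\|w\|_{H^{-1}}=O(t)$. Thus
\begin{equation}\label{eq:onesided}
I_{\lambda,T}(u^t)\ge I_{\lambda,T}(u)-O(t^2)\qquad\text{as }t\downarrow0 .
\end{equation}

For $\ell\in\{s,m\}$ let $\mathcal B_\ell=-\mathcal X^*(-\Delta)^\ell-(-\Delta)^\ell\mathcal X$.
Since $\mathcal X^*+\mathcal X$ is a multiplication operator, $\mathcal B_\ell$ has order at most $2\ell$. The
identity
$$
\|u^t\|_\ell^2-\|u\|_\ell^2=\int_0^t\langle\mathcal B_\ell u^\tau,u^\tau\rangle\,d\tau
$$
is clear for smooth functions and extends to $H$ by density. A change of variables gives
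$$
\frac d{dt}\Big|_{t=0}\int F_T(u^t)\,dx=\int{\rm div}X\,\big(F_T(u)-\tfrac1quf_T(u)\big)dx ,
$$
and the last bracket lies between $0$ and $|u|^q$. Hence (\ref{eq:onesided}) implies
\begin{equation}\label{eq:poho}
\lambda\langle\mathcal B_sv_h,v_h\rangle\le\langle\mathcal B_mv_h,v_h\rangle
+C\|u_h\|_s^{q-2}\int_{\{{\rm div}X<0\}}|v_h|^qdx .
\end{equation}
The last term tends to zero by Step 1, because ${\rm div}X=n$ near $\Sigma$.

Choose $\chi_j$ with support in the interior of $\{\omega_j=1\}$. There the flow is a dilation, so
$\|(\chi_jv_h)^t\|_\ell^2=e^{2(m-\ell)t}\|\chi_jv_h\|_\ell^2$ for small $t$. This means that
$$
\langle\mathcal B_\ell(\chi_jv_h),\chi_jv_h\rangle=2(m-\ell)\|\chi_jv_h\|_\ell^2 .
$$
We apply (\ref{eq:local}) to $\mathcal B_m$, $\mathcal B_s$ and $(-\Delta)^s$, and recall that
$\|v_h\|_s=1$. We get $\langle\mathcal B_mv_h,v_h\rangle\to0$ and
$\langle\mathcal B_sv_h,v_h\rangle\to2(m-s)$. This contradicts (\ref{eq:poho}).
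\QED

\section{A noncompact minimax problem}\label{S:minimax}

Let $N\ge2$ be a power of $2$. A \emph{configuration} is an unordered set of $N$ distinct points of
$\R^{n+1}$, half of them marked with the sign $+$ and half with the sign $-$. We call it
\emph{aligned} if its points lie on a line parallel to $(e,0)$ and their signs, read in that direction,
are $-,+,\dots,-,+$. The aligned configurations form a submanifold of codimension $n(N-1)$.

\begin{Lemma}\label{L:cycle}
There are a closed manifold $\mathcal M_N$ of dimension $n(N-1)$ and a smooth family of configurations
$P(z)$, $z\in\mathcal M_N$, contained in the ball of radius $4/3$ about the origin, with the following
property. Exactly one $P(z)$ is aligned, and at this $z$ the family is transversal to the manifold of
aligned configurations.
\end{Lemma}

\proof
Let $\mathcal M_2=\mathbb S^n$, and let $P(\omega)$ consist of a negative point at $-\omega$ and a positive
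point at $\omega$. Define $\mathcal M_{2N}$ as the quotient of
$\mathbb S^n\times\mathcal M_N\times\mathcal M_N$ by the free involution
$(\omega,z,z')\mapsto(-\omega,z',z)$, and put
$$
P(\omega,z,z')=\big(-\omega+\tfrac14P(z)\big)\cup\big(\omega+\tfrac14P(z')\big).
$$
By induction, each configuration lies in the ball of radius $4/3$ and has barycentre $0$. The two
halves lie in disjoint balls and have barycentres $\mp\omega$.

The remaining assertions are clear for $N=2$. If $P(\omega,z,z')$ is aligned, then $\omega=\pm(e,0)$,
and we choose the representative with the plus sign. As $N$ is even, $P(\omega,z,z')$ is then aligned
exactly when $P(z)$ and $P(z')$ are. This gives existence and uniqueness.

Consider a tangent vector at this point whose image is tangent to the aligned configurations. All
points of the configuration then have the same velocity orthogonal to $(e,0)$. This velocity is zero,
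since the barycentre is fixed. The barycentres of the two halves show that $\dot\omega=0$, and the
induction hypothesis gives $\dot z=\dot z'=0$. Transversality follows by counting dimensions.
\QED

We keep $J$, $Y$, $\eta$, $c_*$ and $\ep_N$ from Section \ref{S:estimates}. Let $\A$ be the set of triples
$\theta=(z,a,\f)$, where $z\in\mathcal M_N$, $a$ is a function from the finite set $P(z)$ to
$[\frac12,2]$, and $\f\in Y$ with $\|\f\|_m\le1$. It is a compact manifold with corners, of dimension
$n(N-1)+N+k$.

For a continuous map $\mathsf h:\A\to H$ define
$$
\Psi_{\mathsf h}:\A\times\mathcal Z_N\to Y\times\R^{N(n+2)},\qquad
\Psi_{\mathsf h}(\theta,\zeta)=\Big(\Pi_Y\mathsf h(\theta),\ \big((\mathsf h(\theta)-\sigma_\zeta,Z_i^l)_m\big)_{i,l}\Big).
$$
The source and the target have the same dimension.

The set $\{(\theta,\zeta):D(\mathsf h(\theta),\zeta)\le\eta\}$ is compact. Indeed, after decreasing $\eta$
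independently of $N$, we see from (\ref{eq:gram}) that $|(\mathsf h(\theta),U_i)_m|\ge\frac12\|U\|_m^2$ on this set.
On the other hand, $U_{y,\mu}\rightharpoonup0$ when $(y,\mu)$ leaves every compact subset of
$\R^n\times(0,\infty)$. The same argument applies to homotopies with values in $\Dm$.

We call $\mathsf h$ \emph{admissible} if $\Psi_{\mathsf h}$ has no zero with $D(\mathsf h(\theta),\zeta)=\eta$, and no zero
with $D(\mathsf h(\theta),\zeta)\le\eta$ and $\theta\in\partial\A$. In this case we write $\deg \mathsf h$ for the degree
modulo $2$ of $\Psi_{\mathsf h}$ at $0$ on the set $\{D(\mathsf h(\theta),\zeta)<\eta\}$. It does not change under
homotopies through admissible maps.

\begin{Lemma}\label{L:degree}
There is $c_1>0$, independent of $N$, with the following property. For every $\tau>0$ there is an
admissible map $\mathsf h_0$ with $\deg \mathsf h_0=1$ such that, for all $\lambda\in J$,
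$$
\max_\A I_\lambda\circ \mathsf h_0\le N\beta+\tau,\qquad \max_{\partial\A}I_\lambda\circ \mathsf h_0\le N\beta-c_1 .
$$
\end{Lemma}

\proof
Here $N$ is fixed. Take a ball $B(x_0,2r_0)\subset\Omega$. For $L>0$ and $\xi=(y,t)\in\R^n\times\R$,
let $W_\xi$ be the bubble with centre $x_0+r_0y$ and scale $e^{-L(2+t)}$. Put
$$
\mathsf g_L(z,a,\f)=\f+\sum_{\xi\in P(z)}{\rm sign}(\xi)\,a(\xi)\,W_\xi ,
$$
and let $\mathsf h_L$ be the orthogonal projection of $\mathsf g_L$ onto $H$.

Let $L\to\infty$. All the scales tend to zero and the centres stay in a compact subset of $\Omega$.
Hence $\|\mathsf h_L-\mathsf g_L\|_m\to0$ uniformly on $\A$. The mutual distances of the points of $P(z)$ are
bounded below. So for any two of the bubbles, either the centres stay apart or the ratio of the
larger scale to the smaller one tends to infinity. The bubbles are thus asymptotically orthogonal, and they tend weakly to zero.
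It follows that
\begin{equation}\label{eq:split}
I_\lambda(\mathsf h_L(z,a,\f))\to I_\lambda(\f)+\sum_{\xi\in P(z)}I_0(a(\xi)U),
\end{equation}
uniformly on $\A$ and for $\lambda\in J\cup\{0\}$. We have $I_0(aU)<\beta$ for positive $a\ne1$, and
$I_\lambda(\f)\le-c\|\f\|_m^2$ for $\f\in Y$, $\lambda\in J$. This proves the energy bounds for
$\mathsf h_0=\mathsf h_L$ with $L$ large.

To compute the degree, put $\mathsf h^t=(1-t)\mathsf g_L+t\mathsf h_L$ for $t\in[0,1]$, and
$$
\Psi^t(\theta,\zeta)=\Big((1-t)\f+t\,\Pi_Y\mathsf h_L(\theta),\ \big((\mathsf h^t(\theta)-\sigma_\zeta,Z_i^l)_m\big)_{i,l}\Big).
$$
Consider any sequence of zeros of these maps with $D(\mathsf h^t(\theta),\zeta)\le\eta$ and $L\to\infty$. The
first component shows that $\f\to0$. By Proposition \ref{P:lower} $i)$ and (\ref{eq:split}),
$$
N\beta+c_*D(\mathsf h^t(\theta),\zeta)\le I_0(\mathsf h^t(\theta))=\sum_\xi I_0(a(\xi)U)+o(1).
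$$
Hence $D\to0$ and $a(\xi)\to1$ for every $\xi$. So for large $L$ the map $\mathsf h_L$ is admissible, and
$\deg \mathsf h_L$ is the degree of $\Psi^0$ on $\{D(\mathsf g_L(\theta),\zeta)<\eta\}$.

At a zero of $\Psi^0$ in this set we have $\f=0$, and $w=\mathsf g_L(\theta)-\sigma_\zeta$ tends to zero as
$L\to\infty$. Both $\mathsf g_L(\theta)$ and $\sigma_\zeta$ are sums of $N$ asymptotically orthogonal bubbles.
Rescale so that $U_i$ becomes $U$, and pass to the weak limit. We find that the points of $P(z)$ can be
labelled so that ${\rm sign}(\xi_i)=(-1)^i$ and
$$
b_i=(b_i^0,\dots,b_i^{n+1}):=\Big(a(\xi_i)-1,\ \frac{y_i-x_i}\mu,\ \frac{\mu_i}\mu-1\Big)\to0 .
$$
Here $y_i$ and $\mu_i$ are the centre and the scale of $W_{\xi_i}$. Therefore
\begin{equation}\label{eq:modulation}
w=\sum_{i,l}(-1)^ib_i^lZ_i^l+O(|b|^2)\quad\text{in }\Dm .
\end{equation}
The function $w$ is orthogonal to all $Z_i^l$, whose Gram matrix is uniformly invertible by
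(\ref{eq:gram}). So $|b|\le C|b|^2$, and $b=0$ for large $L$. This means that $P(z)$ is aligned,
$a\equiv1$, and $\zeta$ is the corresponding chain. Conversely, these data give a zero with $D<\eta$
for large $L$. By Lemma \ref{L:cycle} there is exactly one such zero.

A vector in the kernel of the differential of $\Psi^0$ at this zero has $\dot\f=0$, and then $\dot b=0$
by (\ref{eq:modulation}). By the transversality in Lemma \ref{L:cycle}, the vector vanishes. Thus the zero is
nondegenerate, and $\deg \mathsf h_L=1$.
\QED

We can now prove the main result.

\begin{Theorem}\label{T:main}
Assume (\ref{eq:noncritical}) and (\ref{eq:gap}). For almost every $\lambda>0$ there is a sequence of
nontrivial solutions $u_j\in\widetilde H^m(\Omega)$ of (\ref{eq:problem}) such that
$$
\|u_j\|_s\to0,\qquad \|u_j\|_m\to\infty,\qquad I_\lambda(u_j)\to\infty .
$$
\end{Theorem}

\proof
Fix $J$ as above and $\delta>0$. Let $J_\delta$ be the set of $\lambda\in J$ for which there is no
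solution with $0<\|u\|_s^2\le\delta$. We show that $J_\delta$ has measure zero.

\medskip
\noindent{\bf Step 1.} {\em The minimax level.}

Take $N$, a power of $2$, so large that $4\ep_N<\min\{c_*\eta,c_1,\beta\}$. Let $\mathsf h_0$ be given by Lemma
\ref{L:degree} with $\tau=\ep_N/2$. For all large integers $T$ and all $\lambda\in J$,
$$
\max_\A I_{\lambda,T}\circ \mathsf h_0\le N\beta+\ep_N,\qquad
\max_{\partial\A}I_{\lambda,T}\circ \mathsf h_0\le N\beta-3\ep_N .
$$
Let $\Gamma$ be the set of admissible maps of degree $1$ that agree with $\mathsf h_0$ on $\partial\A$. It does
not depend on $\lambda$ or $T$. Put
$$
c_T(\lambda)=\inf_{\mathsf h\in\Gamma}\ \max_\A I_{\lambda,T}\circ \mathsf h .
$$
This function is nonincreasing on $J$. For each $\mathsf h\in\Gamma$ the map $\Psi_{\mathsf h}$ has a zero with $D<\eta$.
Since $I_{\lambda,T}\ge I_\lambda$, Proposition \ref{P:lower} $ii)$ gives
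\begin{equation}\label{eq:window}
N\beta-\ep_N\le c_T(\lambda)\le N\beta+\ep_N\qquad(\lambda\in J).
\end{equation}
By the same proposition, a continuous map $\mathsf h:\A\to H$ is admissible whenever it agrees with $\mathsf h_0$ on
$\partial\A$ and $\max I_{\lambda,T}\circ \mathsf h<N\beta+3\ep_N$ for some $\lambda\in J$.

\medskip
\noindent{\bf Step 2.} {\em Let $\lambda$ be an interior point of $J$ at which $c_T'(\lambda)$ exists and
$-2c_T'(\lambda)<\delta$. Then $I=I_{\lambda,T}$ has a critical point at level $c=c_T(\lambda)$ with
$\|u\|_s^2\le\delta$.}

Suppose not. By (\ref{eq:AR}), Palais--Smale sequences with $\|u\|_s^2\le\delta$ are bounded, hence
relatively compact. So there is $b\in(0,\ep_N)$ such that
$$
\|\nabla I(u)\|_m\ge b\qquad\text{whenever }|I(u)-c|\le b\text{ and }\|u\|_s^2\le\delta .
$$
Fix $\delta'$ with $-2c_T'(\lambda)<\delta'<\delta$. For small $\tau>0$ choose $\mathsf h\in\Gamma$ with
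$$
\max_\A I_{\lambda-\tau,T}\circ \mathsf h\le c_T(\lambda-\tau)+\tau^2 .
$$
Then $\max I\circ \mathsf h\le c+O(\tau)$. If $u\in \mathsf h(\A)$ and $I(u)\ge c-\tau^2$, then
$$
\|u\|_s^2=\frac2\tau\big(I_{\lambda-\tau,T}(u)-I(u)\big)
\le\frac2\tau\big(c_T(\lambda-\tau)-c_T(\lambda)+2\tau^2\big)\le\delta' .
$$
Now deform $\mathsf h$ along the flow
$$
\dot u=-\chi(I(u))\,\frac{\nabla I(u)}{1+\|\nabla I(u)\|_m},
$$
where $0\le\chi\le1$ is smooth, equals $1$ on $[c-\frac b2,c+\frac b2]$, and vanishes outside $(c-b,c+b)$.
The flow fixes $\mathsf h_0(\partial\A)$ and does not increase $I$. By Step 1, the deformed maps stay in
$\Gamma$ if $\tau$ is small.

The speed of the flow is at most $1$. So there is $t_0>0$, independent of $\tau$, such that trajectories
starting in $\{\|u\|_s^2\le\delta'\}$ stay in $\{\|u\|_s^2\le\delta\}$ up to time $t_0$. During this time
$I$ decreases along them at rate at least $b^2/(1+b)$, as long as $|I-c|\le b/2$. All other points of
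$\mathsf h(\A)$ already lie below the level $c$. For small $\tau$, the map obtained at time $t_0$ therefore has
maximum less than $c$. This contradicts the definition of $c$.

\medskip
\noindent{\bf Step 3.} {\em Conclusion.}

Let $E_T$ be the set of $\lambda\in J$ that do not satisfy the hypothesis of Step 2. By (\ref{eq:window})
we have $\int_J|c_T'|\,d\lambda\le2\ep_N$, so $|E_T|\le4\ep_N/\delta$.

Suppose that $\lambda\in J\setminus E_T$ for infinitely many integers $T$. The critical points from Step 2
are nonzero, since their level is positive. They are bounded in $H$ by (\ref{eq:AR}) and
(\ref{eq:window}). A subsequence converges weakly in $H$, and strongly in $\widetilde H^s(\Omega)$, to a
solution $u$ with $\|u\|_s^2\le\delta$. By Proposition \ref{P:limit}, $u\ne0$. Hence
$\lambda\notin J_\delta$.

We have shown that $J_\delta\subset\liminf_{T\to\infty}E_T$. By Fatou's lemma this set has measure at
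most $4\ep_N/\delta$. Since $J_\delta$ does not depend on $N$ and $\ep_N\to0$, it is a null set.

Finally, cover $(0,\infty)\setminus\{\Lambda_1,\Lambda_2,\dots\}$ by countably many intervals $J$, and take
$\delta=1/j$. For almost every $\lambda>0$ we obtain nontrivial solutions $u_j$ with $\|u_j\|_s\to0$. By
Proposition \ref{P:limit} with $T_h=\infty$, they have no bounded subsequence in $H$. Thus
$\|u_j\|_m\to\infty$ and $I_\lambda(u_j)=\frac mn(\|u_j\|_m^2-\lambda\|u_j\|_s^2)\to\infty$.
\QED

We close with a simple existence result that also applies to the exceptional parameters, apart from the
eigenvalues. For $\lambda<\Lambda_1$ it is contained in \cite{MN}; for $s=0$ and integer $m$ see
\cite{CFP}, \cite{Gaz}.

\begin{Theorem}\label{T:one}
Assume (\ref{eq:noncritical}). If $\lambda>0$ is not an eigenvalue, then (\ref{eq:problem}) has a nontrivial
solution in $\widetilde H^m(\Omega)$.
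\end{Theorem}

\proof
Let $\Lambda_k<\lambda<\Lambda_{k+1}$, and let $Y$ be the span of $\f_1,\dots,\f_k$. The functional $I_\lambda$ has a
positive lower bound on a small sphere in $Y^\perp$. The functional $I_{\lambda,1}$ is nonpositive on $Y$, and
also outside a large ball in $Y\oplus\R\f_{k+1}$. Since $I_\lambda\le I_{\lambda,T}\le I_{\lambda,1}$, each $I_{\lambda,T}$
has the geometry of the linking theorem \cite[Theorem 5.3]{Ra}, with a positive level bounded independently of $T$.

By (\ref{eq:fT}),
$$
\int|f_T(u)|^{q'}dx\le\int uf_T(u)\,dx\le C\big(I_{\lambda,T}(u)-\tfrac12I'_{\lambda,T}(u)u\big).
$$
The operator $(-\Delta)^m-\lambda(-\Delta)^s$ is invertible from $H$ onto its dual. Hence Palais--Smale
sequences are bounded, and the linking theorem gives nonzero critical points $u_T$ that are bounded in $H$
uniformly in $T$. By Proposition \ref{P:limit}, any weak limit of $u_T$ as $T\to\infty$ is a nontrivial solution.
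\QED

\end{document}
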